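\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem,hyperref,tikz}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{ovc}{Orthogonal Vectors Conjecture}
\newtheorem*{lwe}{LWE Conjecture}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\EMD}{EMD}
\DeclareMathOperator{\rd}{rd}

\title{Hardness of Approximate Earth Mover Distance\\
from Orthogonal Vectors and Learning with Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Earth Mover Distance (EMD) matching problem asks for a shortest perfect matching between two lists of $n$ points in $\mathbb{R}^d$. The exact problem needs quadratic time under the Orthogonal Vectors Conjecture, but the known hardness of approximation rests on the stronger Hitting Set Conjecture. The obstacle is that one orthogonal pair barely affects the cost of a matching, so an approximation algorithm may overlook it.

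We overcome this obstacle by hiding the pair among decoys that no efficient algorithm can tell apart from it. Assuming the hardness of Learning with Errors (LWE), we prove the following.
\begin{itemize}
\item Under the Orthogonal Vectors Conjecture, $(1+\epsilon)$-approximate EMD matching has no $n^{2-\delta}\poly(d,1/\epsilon)$ time algorithm. If LWE is subexponentially hard, then polylogarithmic $d$ and $1/\epsilon$ suffice for hardness.
\item Worst-case Orthogonal Vectors reduces, with arbitrarily small loss in the exponent, to finding one planted incidence among independent, uniformly random points and modular hyperplanes.
\item On the Boolean cube, approximate EMD matching has such a truly subquadratic algorithm if and only if exact closest pair does.
\end{itemize}
\end{abstract}

\section{Introduction}

An instance of the \emph{Earth Mover Distance (EMD) problem} consists of two lists $A$ and $B$ of $n$ points in $\mathbb{R}^d$. The cost of a perfect matching between them is the sum of the Euclidean lengths of its edges, and $\EMD(A,B)$ is the least possible cost. In \emph{$(1+\epsilon)$-approximate EMD matching}, the task is to output a perfect matching of cost at most $(1+\epsilon)\EMD(A,B)$.

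In fixed dimension this takes nearly linear time, with a factor $\epsilon^{-O(d)}$ \cite{KNP19}. Much less is possible in high dimensions. Andoni and Zhang \cite{AZ23} approximate EMD in time $n^{2-\Omega(\epsilon^2)}$. Beretta, Cohen-Addad, Jayaram and Waingarten \cite{BCJW25} improve this to $n^{2-\tilde\Omega(\epsilon^{1/3})}$ by a reduction to approximate closest pair. In both bounds the exponent tends to $2$ as $\epsilon$ tends to $0$.

Rohatgi \cite{Roh19} asked for evidence against a running time of $n\cdot\poly(d,\log n,1/\epsilon)$. He proved that exact EMD is quadratically hard under the Orthogonal Vectors Conjecture, by a reduction from closest pair (which is now known to be hard in all efficiently constructible superconstant dimensions \cite{SXY26}). For approximate EMD matching he obtained quadratic hardness at $\epsilon=n^{-\gamma}$, for every $\gamma>0$, from the Hitting Set Conjecture of \cite{AVW16}. From Orthogonal Vectors he obtained only the bound $n^{2\gamma-o(1)}$, which is trivial for $\gamma\le1/2$. The Hitting Set Conjecture was used again for Chamfer mappings in \cite{BIJSW23}. Nearly quadratic query lower bounds are also known for EMD \cite{ABRR25}, but they concern metrics given by an oracle.

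The two conjectures have been difficult to connect. Hitting Set has nearly linear time certificates for both answers, while no truly subquadratic certificate is known for the absence of an orthogonal pair \cite{CGIMPS16}. For EMD the difficulty is concrete. A hard instance of Orthogonal Vectors has a single solution, and an approximate matching can afford to miss it. Thus it has remained open whether approximate EMD is as hard as Orthogonal Vectors, and whether the reduction to closest pair has a converse. We answer both questions for the matching problem, under a standard cryptographic assumption.

\subsection{Our Results}

Our results assume that Learning with Errors is hard. This assumption names no particular exponent. We use it only to disguise instances, and the exponent $2$ comes from Orthogonal Vectors.

\subsubsection{Approximate EMD and the Orthogonal Vectors Conjecture}

In the \emph{Orthogonal Vectors (OV) problem} we must decide whether two lists of $n$ vectors in $\{0,1\}^d$ contain vectors $a$ and $b$, one from each list, with $a\cdot b=0$. We use the moderate-dimension form of the conjecture \cite{GIKW17}.

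\begin{ovc}
There is no $\delta>0$ for which OV has a randomized algorithm with running time $n^{2-\delta}\poly(d)$.
\end{ovc}

The \emph{polylogarithmic} form says that for every $\delta>0$ there is a $\kappa$ such that OV in dimension $\log^\kappa n$ has no $O(n^{2-\delta})$ time algorithm. Both forms are implied by the one used in \cite{Roh19}. The Strong Exponential Time Hypothesis, long the main evidence for these conjectures, was refuted in preprints of October 2026 (see \cite{Gas26}). To our knowledge the conjectures themselves remain open. The two forms above still follow, by \cite{Wil05}, if exhaustive search is essentially optimal for CNF formulas with polynomially many clauses of unbounded width.

In the \emph{Learning with Errors (LWE) problem} \cite{Reg09}, we must distinguish noisy random linear equations in $\lambda$ unknowns modulo $q$ from uniformly random data. Section~\ref{sec:prior} gives the exact definition.

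\begin{lwe}
For every constant $\kappa$ and all large $\lambda$, no circuit of size $\lambda^\kappa$ solves LWE with advantage $1/\lambda^{\kappa}$ for any prime modulus $\lambda^3\le q\le\lambda^\kappa$.
\end{lwe}

The \emph{subexponential} form says that this holds with $2^{\lambda^\beta}$ in place of $\lambda^\kappa$, for some $\beta\in(0,1)$. Both forms are standard, and are supported by reductions from worst-case lattice problems \cite{Reg09}.

\begin{theorem}\label{thm:emd}
Assume the LWE Conjecture. If for some $\delta>0$, $(1+\epsilon)$-approximate EMD matching in $\{0,1\}^d$ can be solved in time $n^{2-\delta}\poly(d,1/\epsilon)$, then the Orthogonal Vectors Conjecture is false.
\end{theorem}

\begin{theorem}\label{thm:polylog}
Assume the subexponential LWE Conjecture and the polylogarithmic Orthogonal Vectors Conjecture. For every $\delta>0$ there is a $C$ such that $(1+1/\log^C n)$-approximate EMD matching on Boolean vectors of dimension $\log^C n$ cannot be solved in $O(n^{2-\delta})$ time.
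\end{theorem}

Both theorems hold even if the output map need not be injective, so they also apply to Chamfer mappings. They hold on average too, over an explicit distribution of inputs.

\subsubsection{Random instances and the Orthogonal Vectors Conjecture}

The main step is a reduction from OV to the following \emph{Planted Incidence problem}. Let $Q$ be the power of two in $[n^3,2n^3)$. Draw $n$ \emph{points} $v_j\in\{1,\dots,m^3\}^m$ and $n$ \emph{hyperplanes} $(u_i,w_i)\in\Z_Q^m\times\Z_Q$, all uniformly and independently. A point $v$ and a hyperplane $(u,w)$ are \emph{incident} if
\[ u\cdot v+w\equiv0\pmod Q. \]
Choose a uniformly random pair $(i^*,j^*)$, and change $w_{i^*}$ to make that pair incident. Given the two lists, the task is to find $(i^*,j^*)$.

\begin{theorem}\label{thm:planted}
Assume the LWE Conjecture and the Orthogonal Vectors Conjecture. For every $\delta\in(0,1]$ and every sufficiently small $\gamma>0$, no $O(n^{2-\delta})$ time algorithm solves Planted Incidence in dimension $m=4\lceil n^\gamma\rceil$ with probability $n^{-\delta/2}$.
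\end{theorem}

Earlier worst-case to average-case reductions from OV end at problems of counting or polynomial evaluation \cite{BRSV17,DLV20}. Hardness of a planted version of OV was put forward as a separate conjecture in \cite{KPR25}. Lattice assumptions give average-case lower bounds for $k$-SUM, though not the exact exponent \cite{BSV21}. We know of no earlier tight reduction, under any standard assumption, from worst-case OV to a planted search problem with independent uniform inputs.

\subsubsection{Approximate EMD and closest pair}

Our reductions close up into a cycle, shown in Figure~\ref{fig:summary}. This gives a converse, for the matching problem and for polynomial dependence on $d/\epsilon$, to the reduction of \cite{BCJW25}.

\begin{theorem}\label{thm:equiv}
Assume the LWE Conjecture. If one of the following holds for some $\delta>0$, then each of them holds for some $\delta>0$.
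\begin{enumerate}[label=(\alph*)]
\item Exact closest pair in $\{0,1\}^d$ can be solved in time $n^{2-\delta}\poly(d)$.
\item $(1+\epsilon)$-approximate EMD matching in $\{0,1\}^d$ can be solved in time $n^{2-\delta}\poly(d,1/\epsilon)$.
\item Planted Incidence can be solved with probability $1/10$ in time $n^{2-\delta}\poly(m)$.
\item Integer OV can be solved in time $n^{2-\delta}\poly(d)$.
\end{enumerate}
\end{theorem}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[box/.style={draw,rounded corners,fill=blue!10,
  minimum width=9em,minimum height=2em},>=latex]
\node[box] (ov) at (0,0) {Integer OV};
\node[box] (pi) at (7,0) {Planted Incidence};
\node[box] (emd) at (7,-1.7) {Approx EMD};
\node[box] (cp) at (0,-1.7) {Closest Pair};
\draw[->] (ov) -- node[above]{Section~\ref{sec:planted} (LWE)} (pi);
\draw[->] (pi) -- node[right]{Section~\ref{sec:emd}} (emd);
\draw[->] (emd) -- node[below]{Appendix~\ref{app:cp}} (cp);
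\draw[->] (cp) -- (ov);
\end{tikzpicture}
\caption{The reductions. Only the top arrow uses an assumption.}
\label{fig:summary}
\end{figure}

These results have limits. We do not derive the Hitting Set Conjecture, and our pair of hypotheses is formally incomparable with it. Our dimension is larger than the $\omega(\log n)$ of \cite{Roh19}. We prove no lower bound for constant $\epsilon$, or for estimating the cost without producing a map.

\section{Preliminaries}

Algorithms are randomized and run on a word RAM. They succeed with probability $2/3$ unless we say otherwise. Logarithms are binary, $n$ is sufficiently large, and \emph{negligible} means $n^{-\omega(1)}$. Two distributions are \emph{close} if their statistical distance is negligible. We identify $\Z_q$ with $\{0,\dots,q-1\}$ when we need integer representatives.

\subsection{Earth Mover Distance}

Input lists may contain repeated points. The cost of a map $\pi:A\to B$ is $\sum_{a\in A}\norm{a-\pi(a)}_2$. We call $\pi$ an \emph{$\epsilon$-good map} if its cost is at most $(1+\epsilon)\EMD(A,B)$, whether or not it is a bijection. An approximate EMD matching is $\epsilon$-good. So is an approximate \emph{Chamfer mapping}, meaning a map of cost at most $(1+\epsilon)\sum_a\min_b\norm{a-b}_2$. The \emph{closest pair} problem asks for $a\in A$ and $b\in B$ at minimum distance.

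\subsection{Variants of Orthogonal Vectors}

The input to \emph{Integer OV} is two lists of $n$ vectors in $\{-n,\dots,n\}^d$. The output is an orthogonal pair, one vector from each list, if such a pair exists. OV is a special case.

In Planted Incidence we always take $m$ to be a multiple of $4$ with $\log^2n\le m\le n$. We write
\[ \X_r=\{1,\dots,m^3\}^r,\qquad W=m^4+1, \]
so that $\norm{v}_1+1\le W$ for every point $v\in\X_m$. A \emph{random incident pair} consists of a uniform $v\in\X_m$ and the hyperplane $(u,-u\cdot v)$, where $u\in\Z_Q^m$ is uniform.

\subsection{Relevant prior work}\label{sec:prior}

Let $\chi$ be the distribution on integers $|x|\le\lambda^2$ with probabilities proportional to $\exp(-\pi x^2/\lambda^2)$. An \emph{LWE sample} with secret $t$ is a pair $(g,\,g\cdot t+e)\in\Z_q^\lambda\times\Z_q$, where $g$ is uniform and $e\sim\chi$. The LWE problem is to distinguish independent samples with a common secret $t\sim\chi^\lambda$ from independent uniform pairs. This is the usual normal form, equivalent to the version with a uniform secret \cite{ACPS09}.

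Call an efficiently computable function $\lambda=\lambda(n)\ge\log^2n$ \emph{secure} if circuits of size $\poly(n)$ have negligible advantage against LWE in dimension $\lambda$, for all primes $\lambda^3\le q\le\poly(n)$. Under the LWE Conjecture, $\lceil n^\gamma\rceil$ is secure for every rational $\gamma>0$. Under the subexponential form, $\lceil\log n\rceil^{\lceil2/\beta\rceil}$ is secure.

Our encoding is a variant of the inner product encryption of Agrawal, Freeman and Vaikuntanathan \cite{AFV11}, modified so that the keys look uniform as well as the ciphertexts. Its analysis uses the punctured trapdoors of \cite{ABB10} in the form given in \cite{MP12}, the rejection sampling of \cite{LW15}, the rounding argument of \cite{BPR12}, and the treatment of LWE with short samples in \cite{BLMR13}. We prove the versions that we need. The idea that hiding an input can turn worst-case hardness into average-case hardness appears, for obfuscation and NP, in \cite{KMNPRY14}.

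\section{Planted Incidence under the Orthogonal Vectors Conjecture}\label{sec:planted}

We want to turn each vector $a$ into a hyperplane and each vector $b$ into a point, so that orthogonality survives and nothing else can be seen. For any $t$ and $r$, the vectors $x=a\otimes t$ and $y=b\otimes r$ satisfy $x\cdot y=(a\cdot b)(t\cdot r)$. Take a secret random matrix $M$. If we replace $x$ by $M^\top x$, and $y$ by a short vector $v$ with $Mv=y$, the inner product is unchanged. Since $v$ is short, we can afford to round $M^\top x$. If $x$ is short, we can also afford to add noise to $y$. We will show that under LWE these two perturbations make both lists look uniform.

Throughout the section, $\lambda$ is secure, $d$ is the dimension of the Integer OV instance, and
\begin{equation}\label{eq:m}
2^{10}d\lambda\log n\le m\le n.
\end{equation}
Let $k=(d+2)\lambda$, and let $q$ be a prime in $[n^{20},2n^{20}]$. Then $m\ge16k\lceil\log q\rceil$. Every sampling procedure below can be run in worst-case time $\poly(m)$ with negligible error, and we ignore this error.

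\subsection{Trapdoors}

A matrix $N\in\Z_q^{h\times r}$ is \emph{regular} on $X\subseteq\Z_q^r$ if every $y\in\Z_q^h$ has $(1\pm2^{-\lambda})|X|/q^h$ preimages in $X$. We start with a form of the leftover hash lemma.

\begin{lemma}\label{lem:regular}
If $h\le k+1$ and $|X|\ge2^{m/4}$, then a uniform $N\in\Z_q^{h\times r}$ is regular on $X$ with probability at least $1-2^{-\lambda}$.
\end{lemma}

\begin{proof}
Let $p_y$ be the fraction of $X$ that is mapped to $y$. Two distinct vectors collide with probability $q^{-h}$, so
\[ \mathbb{E}\sum_y(p_y-q^{-h})^2=\mathbb{E}\sum_yp_y^2-q^{-h}\le1/|X|. \]
By Markov's inequality, regularity fails with probability at most $2^{2\lambda}q^{2h}/|X|$. This is at most $2^{-\lambda}$, because $3\lambda+2h\log q\le4k\log q\le m/4$.
\end{proof}

A \emph{trapdoor} of $N$ for a subspace $S\subseteq\Z_q^h$ is a map $\tau:S\to\{-m,\dots,m\}^r$, computable in $\poly(m)$ time, with $N\tau(s)=s$ for all $s\in S$.

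\begin{lemma}\label{lem:trapdoor}
Let $h\le k$, let $r\in\{m/2,m\}$, and let $S\subseteq\Z_q^h$ be a subspace. In $\poly(m)$ time we can find a matrix $G\in\Z_q^{h\times r/2}$, with columns in $S$, for which the following holds. Choose $N_0\in\Z_q^{h\times r/2}$, $R\in\{0,1\}^{r/2\times r/2}$ and $z\in\Z_q^{r/2}$ uniformly and independently, and put
\[ N=[\,N_0\mid G-N_0R\,]. \]
Then $R$ gives a trapdoor of $N$ for $S$, and the pair $\big(N,(z,-R^\top z)\big)$ is close to uniform.
\end{lemma}

\begin{proof}
The columns of $G$ are the vectors $2^\ell s$, for $s$ in a basis of $S$ and $0\le\ell<\lceil\log q\rceil$, followed by zero columns. Given $s\in S$, write its coordinates in this basis in binary. This gives a Boolean vector $\xi$ with $G\xi=s$. Then $\tau(s)=(R\xi,\xi)$ has entries in $[0,m]$ and satisfies $N\tau(s)=s$.

Append the row $z^\top$ to $N_0$. By Lemma~\ref{lem:regular}, the result is regular on $\{0,1\}^{r/2}$ except with probability $2^{-\lambda}$. For each regular choice, its product with $R$ has independent columns, each within $2^{-\lambda}$ of uniform. The last claim follows.
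\end{proof}

A trapdoor lets us sample short solutions of linear systems. The distribution of the solution is exactly uniform, so it does not reveal which trapdoor was used.

\begin{lemma}\label{lem:sample}
Let $h\le k$ and $r\le m$. Suppose we have a trapdoor of $N\in\Z_q^{h\times r}$ for $S$, and a subspace $V$ with $S+V=\Z_q^h$. For every $y$, the set $\{v\in\X_r:Nv\in y+V\}$ is nonempty, and we can sample from it uniformly in expected time $\poly(m)$.
\end{lemma}

\begin{proof}
Let $\Gamma=\Z_q^h/V$, and write $[x]$ for the class of $x$. By Gaussian elimination, fix a representative in $S$ for each class. Composing with the trapdoor gives a map $\sigma:\Gamma\to\{-m,\dots,m\}^r$ with $[N\sigma(g)]=g$. In particular, $\sigma$ is injective.

Draw $p$ uniformly from $\{1-m,\dots,m^3+m\}^r$, and set
\[ v=p+\sigma([y-Np]). \]
Then $[Nv]=[y]$. Output $v$ if it lies in $\X_r$, and otherwise try again. A trial succeeds whenever $p\in\{1+m,\dots,m^3-m\}^r$, which has probability at least $1-4/m\ge1/2$.

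Fix any $v\in\X_r$ with $[Nv]=[y]$. The choices of $p$ that produce $v$ are exactly the vectors $v-\sigma(g)$ for $g\in\Gamma$. These are distinct, and they all lie in the box from which $p$ is drawn. So every solution is produced by exactly $|\Gamma|$ choices of $p$.
\end{proof}

\subsection{The encoding}

Call two lists $a_1,\dots,a_n$ and $b_1,\dots,b_n$ in $\Z^{d+2}$ \emph{isolated} if all entries have absolute value at most $4n^3$, every vector has an entry equal to $1$, and exactly one pair $(a_{i^*},b_{j^*})$ is orthogonal. All inner products then have absolute value at most $16n^7<q$. Hence no other pair is orthogonal modulo $q$.

Let $V_j=\{b_j\otimes r:r\in\Z_q^\lambda\}\subseteq\Z_q^k$. Define $\rd:\Z_q\to\Z_Q$ by $\rd(x)=\lfloor Qx/q\rfloor$, and apply it to vectors entrywise. The encoding has three steps. It takes $n\poly(m)$ time and does not need to know $(i^*,j^*)$.
\begin{enumerate}
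\item Use Lemma~\ref{lem:trapdoor} to generate $M\in\Z_q^{k\times m}$ with a trapdoor for all of $\Z_q^k$. Draw a uniform $c\in\Z_q^k$.
\item For each $j$, draw $f_j\sim\chi^k$. Use Lemma~\ref{lem:sample} to draw $v_j$ uniformly from
\begin{equation}\label{eq:point}
\{v\in\X_m:Mv+c+f_j\in V_j\}.
\end{equation}
\item For each $i$, draw $t_i\sim\chi^\lambda$ and put $x_i=a_i\otimes t_i$. Set $u_i=\rd(M^\top x_i)$ and $w_i=\rd(c\cdot x_i)$.
\end{enumerate}

The orthogonal pair becomes incident after a small shift.

\begin{lemma}\label{lem:shift}
If $a_i\cdot b_j=0$, then $u_i\cdot v_j+w_i+s\equiv0\pmod Q$ for some $s\in\{0,\dots,W\}$.
\end{lemma}

\begin{proof}
The vector $x_i$ is orthogonal to $V_j$. Let $\tilde u$ and $\tilde w$ be the integer representatives of $M^\top x_i$ and $c\cdot x_i$. By \eqref{eq:point}, there is an integer $\ell$ with
\[ \tilde u\cdot v_j+\tilde w=\ell q-x_i\cdot f_j. \]
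Here $|x_i\cdot f_j|\le4n^3k\lambda^4\le4n^8<q/Q$. Multiply the equation by $Q/q$. Taking floors of the scaled entries of $\tilde u$ and $\tilde w$ decreases the left side by an amount in $[0,W)$. So the integer $u_i\cdot v_j+w_i-\ell Q$ lies strictly between $-W-1$ and $1$.
\end{proof}

The next lemma says that this one relation is all that an efficient algorithm can see.

\begin{lemma}\label{lem:hide}
Encode any isolated lists, and let $Z$ consist of all $v_j$, all $u_i$, and all $w_i$ with $i\ne i^*$. A circuit of size $\poly(n)$ distinguishes $Z$ from the uniform distribution on $\X_m^n\times(\Z_Q^m)^n\times\Z_Q^{n-1}$ with advantage $O(n^{-12})$.
\end{lemma}

\begin{proof}
The simulators in this proof are circuits, so they may depend on the lists and on $(i^*,j^*)$. Their sizes are bounded by a fixed polynomial in $n$, so our bounds are uniform over the lists.

Let $H_0$ be the distribution of $Z$ when $M$ is exactly uniform. If a set \eqref{eq:point} is empty, we choose $v_j$ arbitrarily; this has negligible probability by Lemma~\ref{lem:regular}. By Lemma~\ref{lem:trapdoor}, $Z$ is close to $H_0$. Obtain $H_i$ from $H_0$ by replacing the data of the first $i$ hyperplanes with independent uniform values.

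\medskip\noindent\emph{Step 1: a hyperplane with $i\ne i^*$.}
We compare $H_{i-1}$ with $H_i$. Let $\Lambda=a_i^\top\otimes I_\lambda$ and $S=\ker\Lambda$. The map $\Lambda:\Z_q^k\to\Z_q^\lambda$ is onto, and
\[ \Lambda^\top t=a_i\otimes t,\qquad\Lambda(b_j\otimes r)=(a_i\cdot b_j)\,r. \]
Thus $S+V_j=\Z_q^k$ whenever $a_i\cdot b_j\ne0$, which here holds for all $j$.

The simulator receives $m/2+1$ challenge samples. Write the first $m/2$ as $(C,z)$, with $C\in\Z_q^{\lambda\times m/2}$, and the last as $(c',z')$. Either $z=C^\top t+e$ and $z'=c'\cdot t+e'$, or $z$ and $z'$ are uniform. The simulator chooses $M_0$ and $c$ uniformly subject to $\Lambda M_0=C$ and $\Lambda c=c'$. These are uniform and independent of $t$. It forms $M=[M_0\mid G-M_0R]$ by applying Lemma~\ref{lem:trapdoor} to $S$.

The trapdoor for $S$ suffices to sample every $v_j$, by Lemma~\ref{lem:sample}. Given $(M,c)$, these points have exactly the right distribution, independently of $R$ and the challenge. The simulator draws hyperplanes $1,\dots,i-1$ uniformly, and computes hyperplanes $i+1,\dots,n$ from $(M,c)$ as in the encoding. Finally it sets
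\[ u_i=\rd(z,-R^\top z),\qquad w_i=\rd(z'). \]

Suppose the challenge is uniform. By Lemma~\ref{lem:trapdoor}, the tuple $(M,c,z,-R^\top z,z')$ is close to uniform. Rounding a uniform element of $\Z_q$ gives an element within $Q/q$ of uniform in $\Z_Q$. So the output is within $O(n^{-16})$ of $H_i$.

Suppose instead that the challenge consists of LWE samples, and let $x=a_i\otimes t$. Since $\Lambda G=0$,
\[ M^\top x=(C^\top t,\,-R^\top C^\top t). \]
Hence each entry of $(z,-R^\top z,z')$ differs from the corresponding entry of $(M^\top x,c\cdot x)$ by at most $m\lambda^2\le n^3$ modulo $q$. Such a perturbation can change $\rd$ at only $2n^3Q$ elements of $\Z_q$. We have $x\ne0$ except with probability $2^{-\lambda}$. Also $(M,c)$ is close to uniform and independent of $x$, so $(M^\top x,c\cdot x)$ is close to uniform. The two vectors therefore have the same rounding except with probability $O(mn^3Q/q)=O(n^{-13})$. So the output is within $O(n^{-13})$ of $H_{i-1}$.

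As $\lambda$ is secure, the advantage in distinguishing $H_{i-1}$ from $H_i$ is $O(n^{-13})$.

\medskip\noindent\emph{Step 2: the hyperplane $i=i^*$.}
Now the trapdoor for $S$ samples every point except $v_{j^*}$. However, $w_{i^*}$ is not part of $Z$, so the simulator can discard $(c',z')$ and choose $c$ itself. After forming $M$ as before, it draws $f_{j^*}\sim\chi^k$, a uniform $v_{j^*}\in\X_m$ and a uniform $y\in V_{j^*}$. It then sets
\[ c=y-Mv_{j^*}-f_{j^*}. \]
Given $M$ and $f_{j^*}$, the pair $(v_{j^*},c)$ is uniform among all pairs with $Mv_{j^*}+c+f_{j^*}\in V_{j^*}$. So, given $c$, the point is uniform in \eqref{eq:point}. Except with negligible probability $M$ is regular on $\X_m$, and then $c$ is within $2^{-\lambda}$ of uniform. Thus the new way of choosing $(v_{j^*},c)$ is close to the old one. The rest of Step 1 applies unchanged.

Summing over $i$, the advantage in distinguishing $H_0$ from $H_n$ is $O(n^{-12})$. In $H_n$ the hyperplane data are uniform and independent of the points. It remains to show that the points alone look uniform.

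\medskip\noindent\emph{Step 3: LWE with short samples.}
Let $M'\in\Z_q^{k\times m/2}$ and $v'_1,\dots,v'_n\in\X_{m/2}$ be uniform, and let $f_j\sim\chi^k$. We claim that
\begin{equation}\label{eq:short}
(v'_j,\ M'v'_j+f_j)_{j\le n}
\end{equation}
can be distinguished from uniform on $(\X_{m/2}\times\Z_q^k)^n$ only with negligible advantage.

Consider pairs $(g_j,z_j)_{j\le n}$ with $g_j\in\Z_q^\lambda$ uniform. The case $z_j=Eg_j+f_j$, where $E\sim\chi^{k\times\lambda}$, is indistinguishable from the case of uniform $z_j$. This follows by applying LWE to the $k$ rows in turn. Given such pairs, generate $C\in\Z_q^{\lambda\times m/2}$ with a trapdoor for all of $\Z_q^\lambda$, and draw a uniform $U\in\Z_q^{k\times m/2}$. Sample $v'_j\in\X_{m/2}$ uniformly subject to $Cv'_j=g_j$, and output $(v'_j,\,z_j+Uv'_j)_{j\le n}$.

For every $C$ that is regular on $\X_{m/2}$, the vectors $v'_j$ are jointly close to uniform. If the $z_j$ are uniform, the whole output is therefore close to uniform. Otherwise the second components are $(EC+U)v'_j+f_j$, and $EC+U$ is uniform and independent of all $v'_j$ and $f_j$. The output is then close to \eqref{eq:short}, which proves the claim.

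\medskip\noindent\emph{Step 4: the points.}
In $H_n$, split $M=[M'\mid M'']$ and $v_j=(v'_j,v''_j)$ into halves. Suppose $M''$ is regular on $\X_{m/2}$. Then for all $v'_j\in\X_{m/2}$ and $y_j\in V_j$, the equation
\begin{equation}\label{eq:half}
M''v''_j=y_j-c-(M'v'_j+f_j)
\end{equation}
has the same number of solutions in $\X_{m/2}$, up to a factor $1\pm2^{-\lambda}$. With negligible error, we may thus generate $v_j$ by choosing $v'_j$ and $y_j$ uniformly, and then choosing a uniform solution of \eqref{eq:half}.

A simulator can do this from the data \eqref{eq:short} alone, by generating $M''$ with a trapdoor and choosing $c$ itself. By Step 3, we may replace these data with uniform data. The right sides of \eqref{eq:half} then become independent and uniform, even given $M''$ and all $v'_j$. By regularity, the points $(v'_j,v''_j)$ are jointly close to uniform.
\end{proof}

\subsection{The reduction}

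To finish, we make the orthogonal pair unique, by the method of Valiant and Vazirani \cite{VV86}, and guess its shift.

\begin{theorem}\label{thm:wcac}
Let $\lambda$ be secure, and let $d$ and $m$ satisfy \eqref{eq:m}. Suppose that Planted Incidence in dimension $m$ can be solved in time $T$ with probability at least $p\ge1/n$. Then Integer OV in dimension $d$ can be solved on every input in time $(T+n)\poly(m)/p$. The degree of the polynomial is an absolute constant.
\end{theorem}

\begin{proof}
We may assume $T\le n^3$, since otherwise exhaustive search is fast enough. Let the input vectors be $\bar a_i$ and $\bar b_j$. For each power of two $J\le4n^2$, repeat the following trial $O(W/p)$ times.
\begin{enumerate}
\item Draw independent uniform $g_i,h_j\in\{1,\dots,J\}$. Put $a_i=(J\bar a_i,g_i,1)$ and $b_j=(\bar b_j,1,-h_j)$.
\item Encode these lists. Add an independent uniform shift $s_i\in\{0,\dots,W\}$ to each $w_i$.
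\item Shuffle the points and the hyperplanes, and run the Planted Incidence algorithm for at most $T$ steps. If its answer corresponds to an orthogonal pair of the input, return that pair.
\end{enumerate}
If no trial returns a pair, report that there is none. The running time is as claimed, and a returned pair is always correct.

Suppose the input has $r\ge1$ orthogonal pairs, and consider the $J$ with $2r\le J<4r$. We have $a_i\cdot b_j=0$ exactly when $\bar a_i\cdot\bar b_j=0$ and $g_i=h_j$. The events $g_i=h_j$ are pairwise independent. So the lists are isolated with probability at least $(r/J)(1-r/J)\ge3/16$.

Fix isolated lists. Let $s$ be the least shift that Lemma~\ref{lem:shift} provides for $(i^*,j^*)$. The event $s_{i^*}=s$ has probability $1/(W+1)$ for every outcome of the encoding, so conditioning on it does not change the distribution of $Z$. Under this event, the instance is obtained from $Z$ by shifting each $w_i$ with $i\ne i^*$ at random, setting $w_{i^*}=-u_{i^*}\cdot v_{j^*}$, and shuffling.

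Applied to a uniform $Z$, the same operations give exactly the Planted Incidence distribution. A circuit of size $\poly(n)$ can perform them, run the algorithm, and test whether it finds $(i^*,j^*)$. By Lemma~\ref{lem:hide}, the test passes on the true $Z$ with probability at least $p-O(n^{-12})\ge p/2$. Hence each trial with this $J$ succeeds with probability $\Omega(p/W)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planted}]
Suppose such an algorithm exists. Fix a rational $0<\gamma'\le\gamma/3$ and let $\lambda=\lceil n^{\gamma'}\rceil$. For $d\le n^{\gamma'}$, condition \eqref{eq:m} holds, and Theorem~\ref{thm:wcac} solves OV in time $n^{2-\delta/2+O(\gamma)}$. For larger $d$, exhaustive search takes $\poly(d)$ time. If $\gamma$ is small enough, this contradicts the Orthogonal Vectors Conjecture.
\end{proof}

\section{Approximate EMD under the Orthogonal Vectors Conjecture}\label{sec:emd}

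The advantage of a random instance is that we can manufacture more solutions with exactly the distribution of the planted one. We will add $n$ such decoys. An approximate matching must then contain at least half of the $n+1$ incident pairs, and it has no way to avoid the one that we are looking for.

First we express incidence as closeness in the Boolean cube. A congruence becomes a system of small integer equations once we guess its carries, as in \cite{ALW14}. The sum of the squared residuals is then an inner product, as in \cite{CW19}; a related view of lattice decryption appears in \cite{KS09}. Following \cite{Roh19}, we also add two auxiliary points that cap the cost of a vector with no partner.

\begin{lemma}\label{lem:embed}
Fix an integer $K\ge1$. There are a set $\T$ of at most $(W+1)Q^{1/K}$ tags, a dimension $D=m^{O(K)}$, and vectors $\alpha(h,\mu),\beta(v),\alpha_0,\beta_0\in\{0,1\}^D$ with the following properties, for every hyperplane $h$, tag $\mu$ and point $v$.
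\begin{enumerate}[label=(\roman*)]
\item If $h$ and $v$ are incident, then $\norm{\alpha(h,\mu)-\beta(v)}_2^2=D/2$ for exactly one tag $\mu$, called the true tag of the pair.
\item In all other cases, $\norm{\alpha(h,\mu)-\beta(v)}_2^2\ge D/2+2$.
\item $\norm{\alpha(h,\mu)-\beta_0}_2^2=\norm{\alpha_0-\beta(v)}_2^2=\norm{\alpha_0-\beta_0}_2^2=D/2+2$.
\end{enumerate}
In $m^{O(K)}$ time we can compute any of these vectors, compute a true tag, or sample a uniform tag.
\end{lemma}

\begin{proof}
Let $P$ be the least power of two with $P\ge(W+1)^K$, and let $L=\lceil\log Q/\log P\rceil$. Factor $Q=P_1\cdots P_L$ into powers of two that are at most $P$. Put $Q_\ell=P_1\cdots P_\ell$ and $Q_0=1$. The set $\T=\{0,\dots,W\}^L$ has the required size.

Write the entries of $h=(u,w)$ in this mixed radix, as $(u,w)=\sum_\ell Q_{\ell-1}(u^{(\ell)},w^{(\ell)})$ with digits in $[0,P_\ell)$. Let $S_\ell=u^{(\ell)}\cdot v+w^{(\ell)}$, so that $0\le S_\ell\le(P_\ell-1)W$. With $\mu_0=0$, define
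\[ F=\sum_{\ell=1}^L(S_\ell+\mu_{\ell-1}-P_\ell\mu_\ell)^2. \]
The only real solution of $F=0$ is $\mu_\ell=Q_\ell^{-1}\sum_{j\le\ell}Q_{j-1}S_j$, and these numbers lie in $[0,W]$. They are all integers exactly when $Q$ divides $\sum_jQ_{j-1}S_j=u\cdot v+w$. So $F=0$ for exactly one tag if the pair is incident, and $F\ge1$ in all other cases.

Let $\hat v=(v,1)$. The $\ell$th residual equals $y_\ell\cdot\hat v$, for an integer vector $y_\ell$ that depends only on $(h,\mu)$. Define
\[ a=\Big(\sum_\ell y_\ell\otimes y_\ell,\,1,\,0\Big),\quad b=(\hat v\otimes\hat v,\,0,\,1),\quad a_0=(\mathbf 0,0,1),\quad b_0=(\mathbf 0,1,1). \]
Then $a\cdot b=F$ and $a\cdot b_0=a_0\cdot b=a_0\cdot b_0=1$. All entries are bounded in absolute value by an integer $H=m^{O(K)}$.

For an integer $|z|\le H$, let $\xi(z)\in\{\pm1\}^{2H}$ have $H+z$ positive entries, so that its entries sum to $2z$. Replace each entry $z$ of $a$ and $a_0$ by $\xi(z)\otimes\mathbf 1$, where $\mathbf 1$ has length $2H$. Replace each entry $z$ of $b$ and $b_0$ by $\mathbf 1\otimes\xi(-z)$. This multiplies the four inner products by $-4$, and gives sign vectors of length $D=4H^2((m+1)^2+2)$. Two sign vectors with inner product $-4F$ differ in $D/2+2F$ places. Rewriting the signs as bits gives the required vectors.
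\end{proof}

We can now add the decoys. This step uses no assumption.

\begin{theorem}\label{thm:decoy}
Fix $K$, and let $D$ be as in Lemma~\ref{lem:embed}. Suppose that for $\epsilon=1/(8D)$, an $\epsilon$-good map between lists of $4n$ points in $\{0,1\}^D$ can be found in time $T$. Then Planted Incidence can be solved with probability $1/10$ in time $(T+n)\,n^{3/K}m^{O(K)}$.
\end{theorem}

\begin{proof}
Repeat the following trial $|\T|$ times.
\begin{enumerate}
\item Give each input hyperplane an independent uniform tag.
\item Draw $n$ independent random incident pairs, the \emph{decoys}. Give each decoy hyperplane the true tag of its pair.
\item Shuffle the $2n$ tagged hyperplanes, and shuffle the $2n$ points. Let $A$ consist of the vectors $\alpha(h,\mu)$ followed by $2n$ copies of $\alpha_0$. Let $B$ consist of the vectors $\beta(v)$ followed by $2n$ copies of $\beta_0$.
\item Run the assumed algorithm on $(A,B)$. If its map sends an input hyperplane to an input point incident to it, return that pair.
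\end{enumerate}
The running time follows from $|\T|\le(W+1)(2n^3)^{1/K}$.

Consider one trial, and condition on the planted hyperplane receiving its true tag. This has probability $1/|\T|$ for every input, so the input keeps its distribution. Call the planted pair and the decoys \emph{special}. The $n+1$ special pairs, with their tags, are independent and identically distributed. They are also independent of the other $n-1$ tagged hyperplanes and $n-1$ points. Consequently, given the shuffled lists, the positions of the special pairs and the output map, the planted pair is uniform among the special pairs.

With probability $1-o(1)$, no other pair is incident. Indeed, a uniform hyperplane is incident to a given point with probability $1/Q$. The hyperplane $(u,-u\cdot v')$ of a special pair is incident to another point $v$ only if $u\cdot(v-v')\equiv0\pmod Q$. This has probability at most $1/Q+2^{-m}$, since $v-v'$ has an odd entry except with probability $2^{-m}$. A union bound over $4n^2$ pairs gives $o(1)$.

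Let $r_0=\sqrt{D/2}$ and $r_1=\sqrt{D/2+2}$. Match the special pairs, match the remaining hyperplanes and points to auxiliary points, and match the leftover auxiliary points to each other. This shows that
\[ \EMD(A,B)\le4nr_1-(n+1)(r_1-r_0). \]
A map with $s$ edges of length $r_0$ costs at least $4nr_1-s(r_1-r_0)$. If the map is $\epsilon$-good, it follows that $(n+1-s)(r_1-r_0)\le4\epsilon nr_1$. Since $r_1-r_0\ge1/r_1$ and $r_1^2\le D$,
\[ n+1-s\le4\epsilon nD=n/2. \]
Every edge of length $r_0$ is an incident pair. So with probability $2/3-o(1)$, the map contains at least half of the special pairs. By the symmetry above, it contains the planted pair with probability at least $1/3-o(1)\ge1/4$.

For a fixed input $I$, let $\phi(I)$ be the probability that the map contains the planted pair, given that the tag is true. We have shown that $\mathbb{E}\,\phi(I)\ge1/4$. The trials are independent given $I$, so one of their maps contains the planted pair with probability at least $1-e^{-\phi(I)}\ge\phi(I)/2$. The input has a second incident pair only with probability $o(1)$. The overall success probability is therefore at least $1/8-o(1)\ge1/10$.
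\end{proof}

The proof uses the algorithm's guarantee only on one distribution: that of $(A,B)$ built from $n+1$ random incident pairs with true tags, $n-1$ uniform tagged hyperplanes and $n-1$ uniform points. This is the explicit hard distribution promised in the introduction. It can be sampled in $n\cdot m^{O(K)}$ time.

The remaining theorems follow by composing the reductions. In each proof we may assume $\delta\le1$.

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
The implication (a)$\Rightarrow$(b) is Proposition~\ref{prop:cp}.

For (b)$\Rightarrow$(c), apply Theorem~\ref{thm:decoy} with $K=\lceil6/\delta\rceil$. Both $D$ and $1/\epsilon$ are polynomial in $m$, so the running time is $n^{2-\delta/2}\poly(m)$.

For (c)$\Rightarrow$(d), let $\lambda=\lceil n^\gamma\rceil$ for a small rational $\gamma>0$. Let $m$ be the least multiple of $4$ with $m\ge2^{10}d\lambda\log n$. If $m>n$, then $d\ge\sqrt n$, and exhaustive search takes $\poly(d)$ time. Otherwise Theorem~\ref{thm:wcac} gives time $n^{2-\delta}m^C$, where $C$ does not depend on $\gamma$. For $\gamma\le\delta/(3C)$ this is $n^{2-\delta/2}\poly(d)$.

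For (d)$\Rightarrow$(a), we may assume $d\le n$. For Boolean $a$ and $b$,
\[ \norm{a-b}_2^2-\Delta=(-2a,\ \norm{a}_1-\Delta,\ 1)\cdot(b,\ 1,\ \norm{b}_1). \]
Solve Integer OV for $\Delta=0,1,\dots,d$ in turn, repeating each call $O(\log n)$ times, and return the first orthogonal pair found.
\end{proof}

Theorem~\ref{thm:emd} follows from the implication (b)$\Rightarrow$(d), since OV is a special case of Integer OV.

\begin{proof}[Proof of Theorem~\ref{thm:polylog}]
Choose $\kappa$ so that OV in dimension $d=\log^\kappa n$ has no $O(n^{2-\delta/3})$ time algorithm. Take a secure polylogarithmic $\lambda$, the least $m$ allowed by \eqref{eq:m}, and $K=\lceil6/\delta\rceil$. Then $8D\le\log^Cn$ for some constant $C$. Suppose that approximate EMD matching with this $C$ takes $O(n^{2-\delta})$ time. After padding the vectors with zeros, Theorems~\ref{thm:decoy} and~\ref{thm:wcac} solve OV in dimension $d$ in time $n^{2-\delta/2}\poly(\log n)$. This contradicts the choice of $\kappa$.
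\end{proof}

\appendix

\section{Reducing Approximate EMD Matching to Closest Pair}\label{app:cp}

The reduction of \cite{BCJW25} approximates the cost for general real inputs. We need the matching itself, but only for Boolean inputs. This case follows from the push-relabel method of \cite{LRZ23} and the blocking technique of \cite{VW18}. We include a proof to make Theorem~\ref{thm:equiv} self-contained.

\begin{proposition}\label{prop:cp}
Let $\delta\in(0,1]$. If closest pair in $\{0,1\}^d$ can be solved in time $n^{2-\delta}\poly(d)$, then $(1+\epsilon)$-approximate EMD matching in $\{0,1\}^d$ can be solved in time $n^{2-\delta/3}\poly(d,1/\epsilon)$.
\end{proposition}

\begin{proof}
By the triangle inequality, we may match identical points of $A$ and $B$ and remove them. So assume that all distances between $A$ and $B$ are at least $1$, which gives $\EMD(A,B)\ge n$. Define integer weights $\omega(a,b)=\lceil3\norm{a-b}_2/\epsilon\rceil$. They lie between $1$ and $R=\lceil3\sqrt d/\epsilon\rceil$.

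We maintain a matching, initially empty, and nonnegative integers $y(a)$ and $p(b)$, initially zero. They satisfy three invariants:
\begin{enumerate}[label=(\roman*)]
\item $y(a)\le\omega(a,b)+p(b)$ for all pairs;
\item $y(a)=\omega(a,b)+p(b)-1$ for matched pairs;
\item $p(b)=0$ for unmatched $b$.
\end{enumerate}
Call a pair \emph{tight} if (i) holds with equality. While the set $U$ of unmatched points of $A$ has size greater than $n/R$, perform the following round. Find a maximal matching among the tight pairs in $U\times B$. For each of its pairs $(a,b)$, release the old partner of $b$ if there is one, match $a$ to $b$, and increase $p(b)$ by one. Increase $y(a)$ by one for every other $a\in U$. Maximality preserves (i), and (ii) and (iii) are immediate.

At the start of a round some $b$ is unmatched. So all $y(a)\le R$ by (i) and (iii), and then all $p(b)\le R$ by (ii) and (iii). Each round increases $\sum_ay(a)+\sum_bp(b)$ by $|U|>n/R$. Hence there are at most $2R^2+1$ rounds.

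At the end, the matched pairs have total weight at most $\sum_ay(a)-\sum_bp(b)+n$. By (i), $\sum_ay(a)-\sum_bp(b)$ is at most the weight of any perfect matching, and so at most $3\EMD(A,B)/\epsilon+n$. Matching the remaining points arbitrarily adds weight at most $n$. The resulting perfect matching has Euclidean cost at most $\EMD(A,B)+\epsilon n\le(1+\epsilon)\EMD(A,B)$.

To implement a round, split $U$ and $B$ into $O(\sqrt n+R)$ blocks of size at most $\lceil\sqrt n\rceil$, with $y$ or $p$ constant on each block. By (i), subsets of two blocks contain a tight pair exactly when their closest pair is tight. For each pair of blocks, compute the closest pair among the points not yet chosen in this round, padding with repeated points to equalize sizes. If that pair is tight, choose it and repeat. Otherwise move to the next pair of blocks. This gives a maximal matching after $O(n+R^2)$ calls, each taking $n^{1-\delta/2}\poly(d)$ time. Repeating every call $O(\log(nR))$ times makes all calls correct with probability at least $2/3$, within the claimed running time.
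\end{proof}

\end{document}
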